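\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{A Short Proof of Locality for Site Percolation\\ on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Tran and Nguyen that the critical
probability of site percolation is continuous under local convergence of
transitive graphs whose critical probabilities stay below one. We adapt the
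seed exploration of Diskin, Easo, Radhakrishnan, Sudakov, and Tassion to
finite clusters and iterate it. This gives a finite-size criterion for
percolation on every bounded-degree graph with a polynomial isoperimetric
inequality, and a ball-packing argument supplies that inequality uniformly for
transitive graphs. The proof needs no structure theory, sharp-threshold theorem,
or two-arm estimate.
\end{abstract}

\begingroup
\footnotesize
\tableofcontents
\endgroup

\section{Introduction and main result}

All graphs in this paper are infinite, connected, and locally finite. Loops and
multiple edges do not affect site percolation, so we take graphs to be simple.
Given a graph \(G=(V,E)\) with a root \(o\), let \(\mathbb P_p\) be the law of the
random set \(\omega\subseteq V\) of \emph{open} vertices that contains each vertex
independently with probability \(p\). The critical probability is
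\[
 p_c(G)=\inf\{p:\mathbb P_p(o\text{ lies in an infinite open cluster})>0\}.
\]

\begin{theorem}[Site locality]\label{thm:main}
Suppose that vertex-transitive graphs \(G_n\) converge locally to a
vertex-transitive graph \(G\), and that \(p_c(G_n)<1\) for all large \(n\). Then
\[
 \lim_{n\to\infty}p_c(G_n)=p_c(G).
\]
\end{theorem}

Local convergence is the requirement that, for each \(R\), the ball of radius
\(R\) in \(G_n\) is eventually isomorphic, as a rooted graph, to the ball of radius
\(R\) in \(G\). Theorem~\ref{thm:main} contains the theorem of Tran and Nguyen
\cite[Theorem~1.1]{TN}, which assumes \(\limsup_n p_c(G_n)<1\).

\textbf{Boundary convention.} For \(A\subseteq V\), let \(\partial A\) be the set of
vertices outside \(A\) with a neighbor in \(A\), and put
\(\overline A=A\cup\partial A\). The subgraph induced by \(A\) is \(G[A]\). We write
\(B_r(x)\) for the closed ball of radius \(r\) about \(x\), and \(B_r=B_r(o)\). If all
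degrees are at most \(d\), then \(d\geq2\) and \(|B_r(x)|\leq d^{r+1}\).

\textbf{Cluster convention.} For \(S\subseteq V\), let \(C(S)=C_\omega(S)\) be the
union of the components of \(G[S\cup\omega]\) that meet \(S\). Thus the vertices of
\(S\) are treated as open, and \(S\subseteq C(S)\).

\textbf{Parameter convention.} From Section~\ref{sec:growth} on we write
\(\mathbf P_t=\mathbb P_{1-e^{-t}}\) and \(t_c(G)=-\log(1-p_c(G))\in[0,\infty]\). In
this parametrization, taking the union of independent configurations adds their
parameters.

Section~\ref{sec:prelim} states the four classical facts that we use without proof
and deduces lower semicontinuity. Section~\ref{sec:iso} shows that a transitive
graph of degree \(d\) with \(p_c<1\) satisfies \(|\partial A|\geq|A|^{1/5}/(6d)\).
The next two sections use only such an inequality and a degree bound.
Section~\ref{sec:growth} proves the main estimate: if clusters of size \(k\) are
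likely near every vertex, then a small increase of the parameter joins many of them
together. Section~\ref{sec:induction} iterates this estimate to obtain a finite-size
criterion for percolation, and Section~\ref{sec:main} applies the criterion to
\(G_n\).

Locality was conjectured by Schramm (see \cite{BNP}) and proved for bond
percolation by Easo and Hutchcroft \cite{EH}. The proof for sites in \cite{TN}
follows their strategy. It quotes \cite{CMT} for limits of polynomial growth,
analyzes critical percolation for nonunimodular limits, and treats the remaining
case with the two-ghost inequality, Talagrand's inequality, heat-kernel bounds, and
the finitary structure theory of transitive graphs. None of these is used here. From
\cite{EH} we retain only the general plan of proving a finite-size criterion by an
induction on scales with summable sprinkling.

Our main debt is to the proof of supercritical sharpness for bond percolation by
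Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite[Sections~3--5]{DERST}.
They use the square-root trick to find balls lying midway between two sets, search
these balls for a fully open seed in an independent configuration, attach the
cluster of the seed by sprinkling, and use isoperimetry to bound from below the
number of possible attempts. All of these ideas reappear, with proofs, in
Section~\ref{sec:growth}. They also recover from their theorem the slab theorem of
Grimmett and Marstrand \cite{GM}, whose original proof already combined seeds with
sprinkling. We change their exploration in two ways. It assumes only that clusters
reach a finite size \(k\), and it continues after a failed step, with a score that
keeps track of the pieces left unattached. Its conclusion then has the same form as
its hypothesis, with a larger \(k\), and this is what allows the iteration.

\section{Preliminaries and lower semicontinuity}\label{sec:prelim}

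\subsection{Classical inputs}

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:harris} \emph{Harris's inequality} \cite[Section~2.2]{Grimmett}. Two
decreasing events \(E,F\) of a countable family of independent Bernoulli variables
satisfy \(\mathbb P(E\cap F)\geq\mathbb P(E)\mathbb P(F)\).

\item\label{F:bk} \emph{The BK inequality} \cite[Section~2.3]{Grimmett}. Let
\(E_1,\dots,E_j\) be increasing events depending on finitely many vertices. The
probability that they are witnessed by pairwise disjoint sets of open vertices is at
most \(\prod_i\mathbb P_p(E_i)\).

\item\label{F:sharp} \emph{Subcritical sharpness}
\cite[Theorem~2 and Section~6]{AV}, extending \cite{AB}. For site percolation on a
transitive graph with \(p<p_c\), the open cluster of \(o\) has finite expected size.

\item\label{F:mtp} \emph{Mass transport} \cite[Section~8.2]{LP}. Let \(G\) be
transitive, let \(\Gamma=\operatorname{Aut}(G)\), and let \(\Gamma_x\) be the
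stabilizer of \(x\). Suppose that \(|\Gamma_xy|=|\Gamma_yx|\) for all adjacent
\(x,y\). Then \(\sum_yf(x,y)=\sum_yf(y,x)\) for every \(x\) and every
\(f:V^2\to[0,\infty)\) that is invariant under the diagonal action of \(\Gamma\).
(The hypothesis is unimodularity. It suffices to check it on edges, because
\(|\Gamma_xy|/|\Gamma_yx|\) is multiplicative along paths.)
\end{enumerate}

\subsection{Lower semicontinuity}

This half of the theorem is a standard consequence of \ref{F:sharp}; compare
\cite{DT} and \cite[Section~2]{TN}.

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
If transitive graphs \(G_n\) converge locally to a transitive graph \(G\), then
\(\liminf_np_c(G_n)\geq p_c(G)\).
\end{lemma}

\begin{proof}
Fix \(0<p<p_c(G)\). By \ref{F:sharp}, the set \(C(\{o\})\) has finite expected size
in \(G\). Choose \(R\geq1\) such that the expected number of its vertices at distance
\(R\) from \(o\) is less than one. For vertices \(u,v\) at distance \(R\), let
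\(E_{u,v}\) be the event that some path from \(u\) to \(v\) in \(B_R(u)\) is open
except possibly at \(u\). Then
\[
 \varphi:=\sum_{v:\,\dist(u,v)=R}\mathbb P_p(E_{u,v})<1,
\]
and for large \(n\) this sum has the same value at every vertex \(u\) of \(G_n\).

Suppose that an infinite self-avoiding open path in \(G_n\) starts at \(v_0=o\). Let
\(v_{i+1}\) be its first vertex after \(v_i\) at distance \(R\) from \(v_i\). The
resulting segments, each without its first vertex, are disjoint witnesses for the
events \(E_{v_i,v_{i+1}}\). By \ref{F:bk} and a sum over \(v_1,\dots,v_j\), such a
path exists with probability at most \(\varphi^j\) for every \(j\). Hence
\(p_c(G_n)\geq p\) for large \(n\).
\end{proof}

\section{Uniform isoperimetry}\label{sec:iso}

The hypothesis \(p_c(G_n)<1\) enters only through the next lemma. The idea of
packing balls along three arms to obtain superlinear growth appears in the work of
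Benjamini, Finucane, and Tessera \cite{BFT}.

\begin{lemma}[Four disjoint balls]\label{lem:balls}
If \(G\) is transitive and \(p_c(G)<1\), then \(|B_{3r+1}|\geq4|B_r|\) for every
integer \(r\geq0\).
\end{lemma}

\begin{proof}
By transitivity there are arbitrarily long geodesic segments with midpoint \(o\). By
local finiteness, a subsequence of them converges to a bi-infinite geodesic
\(\gamma=(\gamma_j)_{j\in\mathbb Z}\).

Suppose that every vertex is within distance \(2r\) of \(\gamma\). Then
\(B_n(\gamma_0)\) is covered by the balls \(B_{2r}(\gamma_j)\) with \(|j|\leq n+2r\),
so \(|B_n|=O(n)\). There is therefore an infinite family of spheres about
\(\gamma_0\) of bounded size. For every \(p<1\), almost surely one of these disjoint
spheres is entirely closed. This contradicts \(p_c(G)<1\).

Hence some vertex \(z\) is at distance exactly \(2r+1\) from \(\gamma\). Reindex
\(\gamma\) so that \(\gamma_0\) is a nearest point to \(z\). The four vertices
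\(\gamma_0\), \(\gamma_{2r+1}\), \(\gamma_{-2r-1}\), \(z\) are at mutual distance at
least \(2r+1\). The balls of radius \(r\) about them are thus disjoint, and all four
lie in \(B_{3r+1}(\gamma_0)\).
\end{proof}

We pass from growth to isoperimetry by the averaging argument of Coulhon and
Saloff-Coste \cite{CS}; see also \cite[Lemma~10.46]{LP}. The first case below is the
observation of Soardi and Woess \cite{SW} that nonunimodular graphs are nonamenable.

\begin{proposition}[Uniform isoperimetric inequality]\label{prop:iso}
If \(G\) is transitive of degree \(d\) and \(p_c(G)<1\), then every finite
\(A\subseteq V\) satisfies
\[
 |\partial A|\geq\frac{|A|^{1/5}}{6d}.
\]
\end{proposition}

\begin{proof}
We may assume \(A\neq\varnothing\). Suppose first that there are adjacent \(x,y\) with
\(d^+:=|\Gamma_xy|>d^-:=|\Gamma_yx|\). In the \(\Gamma\)-orbit of the oriented edge
\((x,y)\), every vertex is the tail of \(d^+\) edges and the head of \(d^-\) edges. An
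edge with tail in \(A\) has its head in \(\overline A\), so
\(d^+|A|\leq d^-(|A|+|\partial A|)\). This gives \(|\partial A|\geq|A|/d\).

Otherwise \ref{F:mtp} applies. Let \(j\) be the least integer with \(4^j\geq2|A|\),
and put \(r=(3^j-1)/2\). Iterating Lemma~\ref{lem:balls} from radius zero gives
\(|B_r|\geq4^j\geq2|A|\). Since \(3^5<4^4\) and \(4^j<8|A|\),
\[
 r+1\leq3^j\leq(8|A|)^{4/5}\leq6|A|^{4/5}.
\]
Given \(x\), choose a uniform vertex of \(B_r(x)\), and then a uniform geodesic from
\(x\) to that vertex. Let \(f(x,z)\) be the probability that this geodesic visits
\(z\). The function \(f\) is diagonally invariant and \(\sum_zf(x,z)\leq r+1\), so
\ref{F:mtp} gives \(\sum_xf(x,z)\leq r+1\). If \(x\in A\), then with probability at
least \(1/2\) the geodesic ends outside \(A\), and hence visits \(\partial A\).
Therefore
\[
 \frac{|A|}2\leq\sum_{z\in\partial A}\sum_{x\in A}f(x,z)\leq(r+1)|\partial A|.
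\]
Thus \(|\partial A|\geq|A|^{1/5}/12\), which suffices because \(d\geq2\).
\end{proof}

\section{Cluster growth from seeds}\label{sec:growth}

In this section and the next, \(G\) need not be transitive. We fix \(d\geq2\) and
\(c,\alpha>0\), and assume that
\begin{equation}\label{eq:iso}
 \text{all degrees are at most }d,\qquad
 |\partial A|\geq c|A|^\alpha\quad\text{for every finite }A\subseteq V.
\end{equation}
For \(0<\eps\leq t\), an integer \(s\geq1\), and a real \(k\geq1\), we say that \(G\)
satisfies \(\mathsf H(t,\eps,s,k)\) if every vertex \(x\) belongs to a connected set
\(Q_x\) such that
\begin{equation}\label{eq:H}
 |Q_x|\leq s,\qquad \mathbf P_t\bigl(|C(Q_x)|<k\bigr)\leq e^{-5t/\eps}.
\end{equation}
We also put
\begin{equation}\label{eq:lambda}
 \lambda(\eps,s)=\frac{c\,(1-e^{-\eps})^{2s}}{5d^{2s+1}}.
\end{equation}
It is important that this constant does not depend on \(k\).

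\begin{proposition}[Growth step]\label{prop:growth}
Suppose that \(G\) satisfies \eqref{eq:iso} and \(\mathsf H(t,\eps,s,k)\), and that
\(t<t_c(G)\). Then, for every finite nonempty \(S\subseteq V\) and all real
\(m,\ell>0\),
\begin{equation}\label{eq:growth}
 \mathbf P_{t+(d+1)\eps}\bigl(|C(S)|<mk\bigr)
 \leq\mathbf P_t\bigl(|C(S)|<\ell\bigr)
     +2^m\exp\bigl(-\lambda(\eps,s)\,\ell^\alpha\bigr).
\end{equation}
\end{proposition}

The hypotheses of the proposition remain in force for the rest of this section.

\subsection{Sprinkling by arrows}

Under a probability measure \(\mathbb P\), take three independent objects:
\begin{itemize}
\item a configuration \(\omega\) with law \(\mathbf P_t\);
\item a configuration \(\zeta\) with law \(\mathbf P_\eps\), used to open seeds;
\item a random set of \emph{arrows}, which contains each ordered pair \((u,v)\) of
adjacent vertices independently with probability \(1-e^{-\eps}\).
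\end{itemize}
Let \(\omega'\) be the union of \(\omega\), \(\zeta\), and the set of heads of arrows.
The events \(\{v\in\omega'\}\) are independent and have probability at most
\(1-e^{-t-(d+1)\eps}\). Hence \(\omega'\) is stochastically dominated by
\(\mathbf P_{t+(d+1)\eps}\). The arrows give a closed vertex a separate chance to be
opened from each of its neighbors.

The \emph{label} of a vertex \(u\) consists of its state in \(\omega\) and the set of
arrows with tail \(u\). The labels are independent of each other and of \(\zeta\).

Let \(W\) be a finite set of vertices, which will later be the region already
explored. For \(x\in V\), define
\begin{equation}\label{eq:Z}
 \begin{aligned}
 K_x&=C_{\omega\setminus W}(Q_x\setminus W),\\
 Z_x&=Q_x\cup K_x\cup\{v\in W:\text{there is an arrow from }K_x\text{ to }v\}.
 \end{aligned}
\end{equation}
In words, we grow \(Q_x\) through open vertices outside \(W\), and then follow arrows
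for one step into \(W\). The set \(Z_x\) is connected, contains \(x\), and satisfies
\(Z_x\setminus W=K_x\). It is almost surely finite because \(t<t_c(G)\), and it lies
in \(\omega'\) whenever \(Q_x\subseteq\zeta\). Both \(K_x\) and \(Z_x\) are increasing
functions of the labels outside \(W\), and they depend on no other random variables.

\subsection{Midway edges}

Given \(W^+\subseteq W\), define the increasing events
\[
 I_x=\{Z_x\cap W^+\neq\varnothing\},\qquad
 O_x=\{Z_x\cap(W\setminus W^+)\neq\varnothing\}\cup\{|K_x|\geq k\}.
\]
The next lemma is our counterpart of the mid-ball lemmas of
\cite[Section~4]{DERST}.

\begin{lemma}[Many midway edges]\label{lem:midway}
Let \(W^+\subseteq W\) be deterministic finite nonempty sets. At least
\(c|W^+|^\alpha\) vertices \(y\) have a neighbor \(x\) with
\(\mathbb P(I_x\cap O_y)\geq4/5\).
\end{lemma}

\begin{proof}
We first show that, for every \(x\),
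\begin{equation}\label{eq:neither}
 \mathbb P(I_x^{\mathrm c}\cap O_x^{\mathrm c})
 =\mathbb P\bigl(Z_x\cap W=\varnothing,\ |K_x|<k\bigr)\leq e^{-5}<\frac1{100}.
\end{equation}
If \(Q_x\) meets \(W\), the probability is zero. Otherwise let
\(N=|\partial K_x\cap W|\), and condition on \(\omega\setminus W\), which determines
\(K_x\). The \(N\) vertices of \(\partial K_x\cap W\) receive no arrow from \(K_x\)
with probability at most \(e^{-\eps N}\). They are all closed in \(\omega\) with
probability \(e^{-tN}\), and in that case \(C_\omega(Q_x)=K_x\). Since \(\eps\leq t\),
Jensen's inequality gives
\[
 \mathbb P(I_x^{\mathrm c}\cap O_x^{\mathrm c})
 \leq\mathbb E\bigl[\mathbf 1_{\{|K_x|<k\}}e^{-\eps N}\bigr]
 \leq\mathbb E\bigl[\mathbf 1_{\{|K_x|<k\}}e^{-tN}\bigr]^{\eps/t}
 \leq\mathbf P_t\bigl(|C(Q_x)|<k\bigr)^{\eps/t}.
\]
Now \eqref{eq:neither} follows from \eqref{eq:H}.

Put
\[
 A=W^+\cup\{x:\mathbb P(O_x^{\mathrm c})>1/10\}.
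\]
Every \(x\in A\) has \(\mathbb P(I_x^{\mathrm c})\leq1/10\). For \(x\in W^+\) this
holds because \(x\in Z_x\). For the other vertices of \(A\) it holds because
\(\mathbb P(I_x^{\mathrm c})\,\mathbb P(O_x^{\mathrm c})<1/100\), by \ref{F:harris} and
\eqref{eq:neither}.

The set \(A\) is finite. Indeed, suppose that \(\dist(x,W)\geq k\). On \(I_x\), the
connected set \(Z_x\) contains a path from \(x\) to \(W\), so
\(|K_x|=|Z_x\setminus W|\geq k\). Thus \(I_x\subseteq O_x\), and \eqref{eq:neither}
gives \(\mathbb P(O_x^{\mathrm c})<1/100\). Hence \(x\notin A\).

By \eqref{eq:iso}, \(|\partial A|\geq c|W^+|^\alpha\). Each \(y\in\partial A\) has
\(\mathbb P(O_y^{\mathrm c})\leq1/10\) and has a neighbor \(x\in A\). A union bound
gives \(\mathbb P(I_x\cap O_y)\geq4/5\).
\end{proof}

\subsection{The exploration}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
The set \(C_\omega(S)\) is almost surely finite. It therefore suffices to condition on
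\(C_\omega(S)=U_0\), where \(U_0\) is finite and \(|U_0|\geq\ell\), and to prove that
\begin{equation}\label{eq:goal}
 \mathbb P\bigl(|C_{\omega'}(S)|<mk\bigm|C_\omega(S)=U_0\bigr)
 \leq2^m\exp\bigl(-\lambda(\eps,s)\,\ell^\alpha\bigr).
\end{equation}

\textbf{State.} We run \(J=\lceil c\ell^\alpha/d^{2s+1}\rceil\) rounds, each of which
selects a vertex called its \emph{center}. We maintain two finite sets \(U\) and
\(W\), starting from \(U=U_0\) and \(W=\overline{U_0}\), with the following
properties.
\begin{enumerate}[label=(\roman*)]
\item\label{inv:sets} \(U_0\subseteq U\subseteq S\cup\omega'\) and
\(U\subseteq W\subseteq\overline U\).
\item\label{inv:fresh} Each possible history, including the initial conditioning, is
an event determined by the labels in its set \(W\) and by the restriction of \(\zeta\)
to the balls of radius \(s\) about its centers.
\end{enumerate}
Both hold at the start. There are countably many possible histories. By
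\ref{inv:fresh}, conditionally on any one of them, the labels outside \(W\) and the
states of \(\zeta\) outside those balls have their original product law.

Let \(X\) be the union of the components of \(G[U]\) that meet \(S\), so that
\(U_0\subseteq X\subseteq C_{\omega'}(S)\). Call the other components of \(G[U]\)
\emph{stray}, and let \(D\) be their number. The \emph{score} is
\[
 \Psi=\frac{|X|}k-D.
\]
Initially \(D=0\), so \(\Psi\geq0\).

\textbf{One round.} Apply Lemma~\ref{lem:midway} to the current \(W\) and to
\(W^+=W\cap\overline X\). Since \(U_0\subseteq W^+\), it supplies at least
\(c\ell^\alpha\) vertices \(y\). At most \((J-1)d^{2s+1}<c\ell^\alpha\) vertices are
within distance \(2s\) of an earlier center. We can therefore choose, by a fixed rule,
adjacent vertices \(x,y\) as in the lemma with \(y\) at distance more than \(2s\) from
all earlier centers. This \(y\) is the center of the round, and \(Q=Q_x\cup Q_y\) is
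its \emph{seed}. Note that \(Q\subseteq B_s(y)\), and that this ball is disjoint from
the balls of radius \(s\) about the earlier centers.

Reveal \(\zeta\) on \(Q\). If \(Q\not\subseteq\zeta\), leave \(U\) and \(W\) unchanged.
If \(Q\subseteq\zeta\), reveal the sets \(K_x,K_y,Z_x,Z_y\) of \eqref{eq:Z} and make
the replacements
\[
 U\leftarrow U\cup Z_x\cup Z_y,\qquad
 W\leftarrow W\cup\overline{K_x}\cup\overline{K_y}.
\]
Property \ref{inv:sets} is preserved because \(Z_x\subseteq\omega'\) and
\(K_x\subseteq Z_x\subseteq W\cup K_x\), and likewise for \(y\). Property
\ref{inv:fresh} is preserved because the event that \(K_x\) and \(Z_x\) take given
values is determined by the labels in \(\overline{K_x}\), and likewise for \(y\).

\textbf{Change of score.} Let \(\Delta\Psi\) be the increment of the score in this
round. If \(Q\not\subseteq\zeta\), then \(\Delta\Psi=0\). If \(Q\subseteq\zeta\), we
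add to \(U\) the single connected set \(Z=Z_x\cup Z_y\). This does not shrink \(X\)
and increases \(D\) by at most one, so \(\Delta\Psi\geq-1\).

Suppose that \(Q\subseteq\zeta\) and that \(I_x\cap O_y\) also occurs. By \(I_x\), the
set \(Z\) meets \(\overline X\). It therefore becomes part of \(X\), and no stray
component is created. By \(O_y\), one of two things happens. Either \(K_y\) adds at
least \(k\) new vertices to \(X\), or \(Z\) contains a vertex of
\(W\setminus\overline X\). In the second case that vertex lies in or next to a stray
component, because \(W\subseteq\overline U\), and this component is absorbed into
\(X\). In both cases \(\Delta\Psi\geq1\).

Condition on the history before the round. The event \(Q\subseteq\zeta\) then has some
probability \(\pi\geq(1-e^{-\eps})^{2s}\). The event \(I_x\cap O_y\) depends only on
the labels outside \(W\). It is therefore independent of \(\{Q\subseteq\zeta\}\) and
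still has probability at least \(4/5\). Hence
\[
 \mathbb E\bigl[2^{-\Delta\Psi}\bigm|\text{history}\bigr]
 \leq1-\pi+\pi\Bigl(\frac45\cdot\frac12+\frac15\cdot2\Bigr)
 =1-\frac\pi5
 \leq\exp\Bigl(-\frac{(1-e^{-\eps})^{2s}}5\Bigr).
\]
Iterating over the \(J\) rounds and using \eqref{eq:lambda}, we find that the final
score satisfies
\[
 \mathbb E\bigl[2^{-\Psi}\bigm|C_\omega(S)=U_0\bigr]
 \leq\exp\bigl(-\lambda(\eps,s)\,\ell^\alpha\bigr).
\]
If \(|C_{\omega'}(S)|<mk\), then \(\Psi\leq|X|/k<m\). Markov's inequality now gives
\eqref{eq:goal}.
\end{proof}

\section{The multiscale induction}\label{sec:induction}

\begin{proposition}[Finite-size criterion]\label{prop:criterion}
Given \(d,c,\alpha\), parameters \(0<\eps\leq t\), and an integer \(s\geq1\), there is
\(k=k(d,c,\alpha,t,\eps,s)\) such that every graph \(G\) satisfying \eqref{eq:iso} and
\(\mathsf H(t,\eps,s,k)\) has
\[
 t_c(G)\leq t+(d+2)\eps.
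\]
\end{proposition}

\begin{proof}
\textbf{Choice of constants.} Put
\[
 T=t+(d+2)\eps,\qquad a=\frac\alpha3,\qquad
 M=\sup_{n\geq1}2\exp\bigl(n^a-\lambda(\eps,s)\,n^\alpha\bigr)<\infty.
\]
For integers \(i\geq1\), define
\[
 k_i=\exp\bigl((1+a)^i\bigr),\qquad \eps_i=i^{-2},\qquad
 s_i=\lceil i^{3/a}\rceil,\qquad \lambda_i=\lambda(\eps_i,s_i).
\]
By \eqref{eq:lambda}, \(\log(1/\lambda_i)=O(i^{3/a}\log i)\), whereas \(\log k_i\)
grows exponentially in \(i\). We can therefore choose \(i_0\) such that
\begin{equation}\label{eq:sums}
 (d+1)\sum_{i\geq i_0}\eps_i\leq\eps,\qquad
 \sum_{i\geq i_0}\exp(-k_i^a)\leq1,
\end{equation}
and such that, for every \(i\geq i_0\),
\begin{equation}\label{eq:large}
 (M+1)e^{-i^3}\leq e^{-5Ti^2},\qquad \lambda_ik_i^a\geq3.
\end{equation}
Set \(k=k_{i_0}\). None of these choices depends on the graph.

Let \(G\) satisfy the hypotheses, and suppose for a contradiction that \(t_c(G)>T\).
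For \(i\geq i_0\), put
\[
 t_i=t+(d+1)\eps+(d+1)\sum_{i_0\leq j<i}\eps_j,\qquad
 M_i=M+\sum_{i_0\leq j<i}\exp(-k_j^a).
\]
By \eqref{eq:sums}, we have \(\eps_i\leq t\leq t_i\leq T<t_c(G)\) and
\(M_i\leq M+1\). We claim that, for every \(i\geq i_0\),
\begin{equation}\label{eq:induction}
 \mathbf P_{t_i}\bigl(|C(S)|<k_i\bigr)\leq M_i\exp(-|S|^a)
 \qquad\text{for every finite nonempty }S\subseteq V.
\end{equation}

\textbf{Base case.} Apply Proposition~\ref{prop:growth} with the assumed
\(\mathsf H(t,\eps,s,k)\), taking \(m=1\) and \(\ell=|S|\). The first term on the right
of \eqref{eq:growth} vanishes, and the second is at most \(M\exp(-|S|^a)\) by the
definition of \(M\).

\textbf{Inductive step.} Assume \eqref{eq:induction} for some \(i\geq i_0\). For each
\(x\), let \(Q_x\) be any connected set of exactly \(s_i\) vertices containing \(x\).
By \eqref{eq:induction} and \eqref{eq:large},
\[
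 \mathbf P_{t_i}\bigl(|C(Q_x)|<k_i\bigr)\leq(M+1)e^{-i^3}\leq e^{-5t_i/\eps_i}.
\]
Thus \(\mathsf H(t_i,\eps_i,s_i,k_i)\) holds. Apply Proposition~\ref{prop:growth} with
these parameters and with
\[
 m=k_i^a,\qquad \ell=\max\{k_i,|S|\}.
\]
Then \(mk_i=k_{i+1}\). Since \(|C(S)|\geq|S|\), the events \(\{|C(S)|<\ell\}\) and
\(\{|C(S)|<k_i\}\) coincide. Moreover, \eqref{eq:large} gives
\[
 \lambda_i\ell^\alpha\geq\lambda_ik_i^{2a}|S|^a\geq3k_i^a|S|^a\geq2k_i^a+|S|^a.
\]
As \(2^m\leq\exp(k_i^a)\), inequality \eqref{eq:growth} yields
\[
 \mathbf P_{t_{i+1}}\bigl(|C(S)|<k_{i+1}\bigr)
 \leq M_i\exp(-|S|^a)+\exp(-k_i^a-|S|^a)
 =M_{i+1}\exp(-|S|^a).
\]
This proves \eqref{eq:induction}.

Since \(t_i\leq T\) and \(k_i\to\infty\), it follows that
\(\mathbf P_T(|C(S)|<\infty)\leq(M+1)\exp(-|S|^a)\). The right side is less than one
when the finite set \(S\) is large enough. Some vertex of \(\partial S\) then lies in
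an infinite open cluster with positive \(\mathbf P_T\)-probability, contradicting
\(t_c(G)>T\).
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lsc}, it remains to show that \(\limsup_nt_c(G_n)\leq t_c(G)\). We
may assume that \(t_c(G)<\infty\). Fix \(t>t_c(G)\) and \(0<\eps\leq t\), and let
\(d\) be the degree of \(G\).

\par\noindent\textbf{1.} By Kolmogorov's zero--one law, \(G\) has an infinite open
cluster \(\mathbf P_t\)-almost surely. The probability that \(B_r\) meets such a
cluster tends to one as \(r\to\infty\), so we can fix \(r\) with
\[
 \mathbf P_t^G\bigl(|C(B_r)|<\infty\bigr)\leq e^{-5t/\eps}.
\]
Put \(s=|B_r|\), and let \(k\) be given by Proposition~\ref{prop:criterion} with
\(c=1/(6d)\) and \(\alpha=1/5\).

\par\noindent\textbf{2.} Put \(R=r+\lceil k\rceil\). A path from \(B_r\) visits at
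least \(k\) vertices before it leaves \(B_R\). The event \(\{|C(B_r)|<k\}\) is
therefore unchanged when \(\omega\) is replaced by \(\omega\cap B_R\), and its
probability depends only on the rooted ball of radius \(R\). For large \(n\), every
ball of radius \(R\) in \(G_n\) is isomorphic to that of \(G\). Hence \(G_n\) satisfies
\(\mathsf H(t,\eps,s,k)\) with \(Q_x=B_r(x)\).

\par\noindent\textbf{3.} For large \(n\), the graph \(G_n\) has degree \(d\) and
\(p_c(G_n)<1\). By Proposition~\ref{prop:iso}, it satisfies \eqref{eq:iso} with the
constants of Step~1. Proposition~\ref{prop:criterion} now gives
\[
 \limsup_nt_c(G_n)\leq t+(d+2)\eps.
\]
Letting \(\eps\downarrow0\) and then \(t\downarrow t_c(G)\) proves the theorem.
\end{proof}

\begin{remark}[Bond percolation]
The same criterion gives upper semicontinuity for bond percolation, which is the hard
half of the theorem of \cite{EH}. Bond percolation on \(G\) is site percolation on its
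line graph, and Proposition~\ref{prop:criterion} does not require transitivity. The
proof of Lemma~\ref{lem:balls}, and hence Proposition~\ref{prop:iso}, applies equally
when the bond threshold is less than one. If a finite edge set \(F\) has endpoint set
\(A\), then \(|A|\geq|F|/d\), and the boundary of \(F\) in the line graph has at least
\(|\partial A|\) elements. Thus the line graphs satisfy \eqref{eq:iso} with constants
depending only on \(d\). One repeats Steps 1--3, taking \(Q_e\) to be the edge set of
a ball of radius \(r\geq1\) about an endpoint of \(e\).
\end{remark}

\end{document}
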